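# Scattering and Thermodynamics in the Massless Spin-Boson Model – A Trace Formula and a Levinson Theorem at Every Coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** In quantum mechanics, the Birman–Krein formula recovers the density of states from the scattering matrix, and Levinson's theorem turns the same data into a count of states. Dashen, Ma and Bernstein proposed in 1969 that the free energy of a quantum field is likewise determined by its vacuum scattering matrix. Their formula involves singular forward amplitudes and has remained formal. We prove a resummed form of it for an $N$-level atom coupled to a massless Bose field, at every coupling and every temperature. A Levinson theorem follows: the mean time delay of black-body radiation, integrated over the temperature, is a universal multiple of $\log N$. For the two-level atom the integral equals $(12/\pi)\log 2$, whatever the level spacing, the coupling constant and the ultraviolet cut-off. At small coupling, the analytic continuation of this time delay yields the complex resonance energy.

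## 1 Introduction

This paper concerns an atom with finitely many levels coupled to a massless Bose field. We show that its free energy, the number of its levels and its resonance can be read off from the scattering operator $S$. Our starting point is the work of Ballesteros, Deckert and Hänle [7], who expressed the one-boson amplitude through the dilated resolvent at small coupling, in analogy with Simon's theorem [24]. In quantum mechanics, scattering and spectrum are also tied together globally, by the Birman–Krein formula [9] and Levinson's theorem. The field-theoretic counterpart proposed by Dashen, Ma and Bernstein [11] involves processes with any number of bosons. It reads

$$F(\beta)=-\frac1{2\pi i}\int_0^\infty dE\,e^{-\beta E}\operatorname{Tr}_c\log S(E),\tag{1.1}$$

where $F$ is the change of free energy and $\operatorname{Tr}_c$ is a connected trace on the energy shell. This formula underlies the rule that a narrow resonance counts as one state [12]. Its terms contain forward amplitudes, which are singular from three particles on. These singularities have been treated perturbatively and in integrable examples [8, 23], and the lack of a sharp formula is stressed in [3]. We know of no rigorous version for an interacting quantum field. We give one by replacing the connected trace with the expectation per unit time in a long thermal pulse.

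The rigorous formulas for scattering amplitudes in [4, 6, 7, 20] concern one-boson processes. Levinson theorems for a single photon scattering off emitters appear in [27]. Asymptotic completeness for the massless Spin-Boson model was established at small coupling in [13, 16], building on [14]; see [19] for a general criterion. We need it at every coupling and therefore include a proof (Lemma 3.5).

Several classical ideas enter the argument. A coherent state acts on the atom as a classical drive [22], and thermal radiation acts as a random drive. We expand observables in normal-ordered fields with retarded coefficients, as in [18], and use boson number bounds for compactness, as in [10, 17]. From these we deduce that the undriven atom forgets its past, uniformly over all pasts. This has two consequences. The dynamics is stable under changes of the Hamiltonian uniformly in time, which makes $S$ differentiable. The randomly driven atom is also ergodic, because it forgets its past whenever the drive happens to be small for a long time. This last mechanism is familiar from randomly forced equations [15].

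### 1.1 The Spin-Boson model

Let $\mathfrak h=L^2(\mathbb R_+;\mathbb C^d)$ describe $d$ partial waves with dispersion relation $\omega(k)=k$. Inner products are antilinear in the first argument. On the Fock space $\mathcal F$, with vacuum $\Omega$, we write
$$H_f=d\Gamma(\omega),\qquad \phi(u)=a(u)+a^*(u),\qquad W(\alpha)=e^{a^*(\alpha)-a(\alpha)},\qquad \varepsilon(\alpha)=W(\alpha)\Omega .$$
On $\mathcal H=\mathbb C^N\otimes\mathcal F$ we consider

$$H=K+H_f+\sum_{j=1}^dG_j\otimes\phi(v_j),\tag{1.2}$$

where $K$ and the $G_j$ are Hermitian matrices. Fix $\delta\in(0,\frac12)$, and let $\mathcal V\subset\mathfrak h$ be the Hilbert space with norm
$$\|u\|_{\mathcal V}^2=\sum_{l=0}^3\Big(\int_0^1k^{2l-2-2\delta}|u^{(l)}|^2dk+\int_1^\infty k^2|u^{(l)}|^2dk\Big).$$
The group $e^{it\omega}$ is strongly continuous on $\mathcal V$, and

$$|\langle u,e^{-it\omega}u'\rangle|\le C\|u\|_{\mathcal V}\|u'\|_{\mathcal V}(1+|t|)^{-2-2\delta}.\tag{1.3}$$

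To see (1.3), cut the integral smoothly at $k\sim1/|t|$ and integrate the outer part by parts three times. We make the following assumptions, none of which requires a small coupling.

- **(H1)** $v_j\in\mathcal V$, and $v_1(k),\dots,v_d(k)$ is a basis of $\mathbb C^d$ for every $k>0$.
- **(H2)** $K,G_1,\dots,G_d$ have no common invariant subspace except $0$ and $\mathbb C^N$.
- **(H3)** $\inf\sigma(H)$ is a simple eigenvalue, with normalized eigenvector $\Psi$.

We always subtract the ground-state energy from $K$, so that $H\ge0$ and $H\Psi=0$.

In the model of [7] only the s-wave interacts. It is the case $N=2$, $d=1$ and

$$K=\operatorname{diag}(e_1,0)-\lambda_0,\qquad G_1=g\sigma_1,\qquad v_1(k)=\sqrt{4\pi}\,k^{1/2+\mu}e^{-k^2/\Lambda^2},\tag{1.4}$$

with $e_1>0$, $\mu\in(0,\frac12)$ and ground-state energy $\lambda_0$. It satisfies (H1)–(H3), with $\delta<\mu$, for every $g\neq0$; see (A1) in Appendix A.

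### 1.2 Dilations

The dilations $(D_\kappa h)(k)=e^{-\kappa/2}h(e^{-\kappa}k)$ form a strongly continuous group on $\mathfrak h$ and on $\mathcal V$. For the model (1.4), the operator $\Gamma(D_\kappa)(H+\lambda_0)\Gamma(D_\kappa)^*$ continues analytically to $\kappa=i\theta$, $0<\theta<\pi/16$. For small $g$ the continued operator has an eigenvalue $\lambda_1$ near $e_1$, the resonance; see (A2).

### 1.3 Scattering theory

For $\alpha\in\mathcal V$, the asymptotic Weyl operators, the wave operators and the scattering operator are given by
$$W_\pm(\alpha)=\lim_{t\to\pm\infty}e^{itH}W(e^{-it\omega}\alpha)e^{-itH},\qquad \Omega_\pm\varepsilon(\alpha)=W_\pm(\alpha)\Psi,\qquad S=\Omega_+^*\Omega_- .$$
The operator $S$ acts on $\mathcal F$ and commutes with $H_f$. Its one-boson block is the object studied in [7].

### 1.4 Thermodynamics and thermal pulses

Define the finite-volume Hamiltonian $H^\epsilon$ by keeping the modes $k\in\epsilon\mathbb N\cap(0,1/\epsilon]$, with couplings $\sqrt\epsilon\,v_j(k)$. The partition function, free energy and thermal energy of the atom are
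$$Z(\beta)=\lim_{\epsilon\to0}\frac{\operatorname{Tr}e^{-\beta H^\epsilon}}{\operatorname{Tr}e^{-\beta H_f^\epsilon}},\qquad F=-\beta^{-1}\log Z,\qquad \mathcal E=-\partial_\beta\log Z.$$
The limit exists by Lemma 3.9.

Let $n_\beta(k)=(e^{\beta k}-1)^{-1}$, and let $\mathsf B$ be a standard two-sided complex Brownian motion in $\mathbb C^d$. Fix a smooth function $\zeta$ with values in $[0,1]$ that vanishes near $0$ and equals $1$ on $[1,\infty)$. A *thermal pulse* of duration $L$ is the density matrix
$$\rho_{\beta,L}=\mathbb E\,|\varepsilon(\alpha_L)\rangle\langle\varepsilon(\alpha_L)|,\qquad \alpha_L(k)=\zeta(Lk)\sqrt{\frac{n_\beta(k)}{2\pi}}\int_0^Le^{iks}\,d\mathsf B(s).$$
This is Planck radiation switched on for a time $L$. The factor $\zeta$ removes wavelengths longer than the pulse. Almost surely $\alpha_L\in\mathcal V$, and

$$\lim_{L\to\infty}\frac1L\operatorname{Tr}(\rho_{\beta,L}H_f)=\frac d{2\pi}\int_0^\infty k\,n_\beta(k)\,dk=\frac{\pi d}{12\beta^2}.\tag{1.5}$$

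## 2 Main results

We call $H_\kappa$ a *smooth family* if (H1)–(H3) hold for each $\kappa$ and if, before the ground-state energy is subtracted, $K$, $G_j$ and $v_j\in\mathcal V$ are $C^1$ functions of $\kappa$. A dot denotes the derivative at $\kappa=0$, and we omit the index $\kappa=0$.

**Theorem 2.1 (Trace formula).** *Let $H_\kappa$ be a smooth family. Then $S_\kappa$ is unitary, and $S_\kappa\varepsilon(\alpha)$ is norm differentiable for every $\alpha\in\mathcal V$. Let $Q$ be the closure of the symmetric operator $iS^*\dot S$ on the span of these coherent vectors. For every $\beta>0$,*

$$\lim_{L\to\infty}\frac1L\operatorname{Tr}(\rho_{\beta,L}\,Q)=\dot F(\beta).\tag{2.1}$$

*The fluctuations vanish as well: $(L^{-1}Q-\dot F(\beta))\rho_{\beta,L}^{1/2}\to0$ in Hilbert–Schmidt norm.*

Suppose now that $kv_j'\in\mathcal V$ for all $j$, as is the case in (1.4). Then

$$H_\kappa=e^\kappa\,\Gamma(D_\kappa)H\Gamma(D_\kappa)^*\tag{2.2}$$

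is a smooth family, and $S_\kappa=\Gamma(D_\kappa)S\Gamma(D_\kappa)^*$. If the energy shells of $H_f$ are identified by dilation, then $S_\kappa(E)=S(e^{-\kappa}E)$. Thus $Q$ represents the energy $E$ times the Eisenbud–Wigner time delay $-iS(E)^*S'(E)$. With this $Q$, the *mean time delay* of radiation at temperature $T$ is
$$\bar\tau(T):=\lim_{L\to\infty}\frac{\operatorname{Tr}(\rho_{1/T,L}\,Q)}{\operatorname{Tr}(\rho_{1/T,L}\,H_f)}.$$
It is defined by $S$ alone.

**Theorem 2.2 (Levinson theorem).** *Assume (H1)–(H3) and $kv_j'\in\mathcal V$. Then $\bar\tau(T)$ exists for all $T>0$. With improper integrals,*

$$\mathcal E(1/T)=\frac{\pi d}{12}\,T^2\,\bar\tau(T),\qquad \log Z(\beta)=\frac{\pi d}{12}\int_0^{1/\beta}\bar\tau(T)\,dT,\tag{2.3}$$

*and*

$$\int_0^\infty\bar\tau(T)\,dT=\frac{12}{\pi d}\,\log N.\tag{2.4}$$

**Theorem 2.3 (The resonance).** *For the model (1.4), $Z$ extends holomorphically to $|\arg\beta|<3\pi/4$, so that $\bar\tau$ extends meromorphically. Fix $\theta\in(0,\pi/16)$ and let $g\neq0$ be small enough. As $|\beta|\to\infty$ along the ray $\arg\beta=(\pi+\theta)/2$,*
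$$Z(\beta)=e^{-\beta(\lambda_1-\lambda_0)}\big(1+O(|\beta|^{-\mu})\big),\qquad \frac{\pi}{12\beta^2}\,\bar\tau(1/\beta)=\lambda_1-\lambda_0+O(|\beta|^{-1-\mu}).$$

**Remark 2.4.** Formula (2.1) gives a meaning to the derivative of (1.1), with all boson numbers summed. For a linear scatterer, $S=\Gamma(s)$, its left side would be $\frac i{2\pi}\int n_\beta\,\partial_\kappa\log\det s(k)\,dk$, which is the Birman–Krein expression. We make no claim about the convergence of the expansion of (1.1) into connected $n$-boson terms.

**Remark 2.5.** Only one of the $N$ levels survives as a bound state (Lemma 3.5), and (2.4) counts the others. The right side is proportional to the change of the impurity entropy of [2] between zero and infinite temperature. Theorem 2.3 shows that the resonance enters with weight exactly one, as the rule of [12] predicts.

Below, $C$ denotes constants that may change from line to line and may depend on the model.

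## 3 Proof of the main results

Section 3.1 expresses $S$ through a driven dynamics. Section 3.2 sets up a normal-ordered expansion, and Section 3.3 derives the key estimates from it. The three theorems are proved in Sections 3.4–3.6. Complex conjugation reverses time and maps (1.2) to a Hamiltonian of the same kind, so every statement has a time-reversed version.

### 3.1 Preliminary scattering formula

For a locally integrable Hermitian matrix function $b$, let $U_b(t,s)$ be the propagator of $H+b(t)$, and put $I_b(t,s)=e^{itH}U_b(t,s)e^{-isH}$. The Dyson series in $b$ converges in norm. If $b\in L^1$, then $I_b$ has norm limits at infinite times. For $x=(t,u)\in\mathbb R\times\mathcal V$ and $\alpha\in\mathcal V$, set
$$h_x=e^{it\omega}u,\qquad \xi_x(\alpha)=2\operatorname{Re}\langle h_x,\alpha\rangle,\qquad b_\alpha(t)=\sum_j\xi_{(t,v_j)}(\alpha)\,G_j .$$
By (1.3), $b_\alpha\in L^1$. In the interaction picture of $H_f$, conjugation by $W(\alpha)$ adds $\xi_x(\alpha)$ to $\phi(h_x)$. Hence

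$$U_b(t,0)W(\alpha)=W(e^{-it\omega}\alpha)\,U_{b+b_\alpha}(t,0).\tag{3.1}$$

It follows that $W_\pm(\alpha)$ exists as a norm limit, and that

$$W(\alpha)=W_\pm(\alpha)I_{b_\alpha}(\pm\infty,0),\qquad W_-(\alpha)=W_+(\alpha)I_{b_\alpha}(\infty,-\infty).\tag{3.2}$$

The operators $W(e^{-it\omega}\alpha)$ tend weakly to $e^{-\|\alpha\|^2/2}$, so eigenvectors of $H$ are vacua for $W_\pm$. Therefore $J_\pm(\psi\otimes\varepsilon(\alpha))=W_\pm(\alpha)\psi$ defines isometries $J_\pm:\mathcal H_{pp}\otimes\mathcal F\to\mathcal H$. They intertwine $H\otimes1+1\otimes H_f$ with $H$, and $\Omega_\pm=J_\pm(\Psi\otimes\cdot)$. From (3.2),

$$S\varepsilon(\alpha)=W(\alpha)\,\Omega_+^*\,I_{b_\alpha}(\infty,-\infty)\Psi.\tag{3.3}$$

Differentiating (3.1) at $\alpha=0$ gives the pull-through formula

$$a(h)U_b(t,0)=U_b(t,0)a(e^{it\omega}h)-i\sum_j\int_0^t\langle h,e^{-i(t-s)\omega}v_j\rangle\,U_b(t,s)G_jU_b(s,0)\,ds .\tag{3.4}$$

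### 3.2 General ingredients

From now on $x=(t,u)$ has $t\ge0$. We write $a_x=a(h_x)$ and $|x|=(1+t)^{-1-2\delta}\|u\|_{\mathcal V}$.

**Definition 3.1.** $\mathcal P_r$ is the set of $\psi\in\mathcal H$ such that $\|a_{x_1}\cdots a_{x_n}\psi\|\le r^n|x_1|\cdots|x_n|$ for all $n\ge0$ and all $x_i$. We use the same definition on $\mathcal H\otimes\ell^2$, and hence, by purification, for density matrices.

**Lemma 3.2.** *There is $r_0$, uniform for $G_j$ and $v_j$ in bounded sets, such that the following holds for $r\ge r_0$.*

*(a) $\mathcal P_r$ is closed and absolutely convex. It is invariant under contractions on $\mathbb C^N$ and under every $U_b(t,s)$ with $t\ge s$.*

*(b) $\phi(u)\mathcal P_r\subset C_r\|u\|_{\mathcal V}\mathcal P_{2r}$.*

*(c) The unit vectors in $\mathcal P_r\cap D(H_f)$ are total. Moreover $\Psi\in\mathcal P_r$, and*

$$a(k)\Psi=-\sum_jv_j(k)(H+k)^{-1}G_j\Psi.\tag{3.5}$$

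*Proof.* (a) Let $\mathcal P^n$ be the closed, absolutely convex set defined by the bounds up to order $n$. It is invariant under contractions on $\mathbb C^N$. Assume that $\mathcal P^{n-1}$ is invariant under the propagators, and let $\psi\in\mathcal P^n$ and $x=(\tau,u)$. By (3.4) and (1.3), $a_xU_b(t,0)\psi$ lies in $\mathcal P^{n-1}$ multiplied by
$$\|u\|_{\mathcal V}\Big(r(1+\tau+t)^{-1-2\delta}+C\int_\tau^{\tau+t}(1+s)^{-2-2\delta}ds\Big).$$
This factor is at most $r|x|$ for large $r$, which completes the induction.

(b) Commute $a^*(u)$ to the left. Then use (1.3), the bound $\|a^*(u)\eta\|\le\|a(u)\eta\|+\|u\|\|\eta\|$, and $n+1\le2^n$.

(c) The vectors $e\otimes\varepsilon(\alpha)$ with $\|e\|=1$ and $\|\alpha\|_{\mathcal V}$ small lie in $\mathcal P_r\cap D(H_f)$ and are total. Averaging $e^{-itH}\psi$ over time shows that a nonzero multiple of $\Psi$ lies in $\mathcal P_r$. Apply (3.4) to $\Psi$ with $b=0$ and let $t\to\infty$. The first term vanishes, and we obtain (3.5). The induction of (a), without that term, gives $\Psi\in\mathcal P_r$. ∎

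We always take $r\ge r_0$.

**Definition 3.3.** Let $\nu$ be a positive measure on $[0,\infty)\times\mathcal V$. A vector- or operator-valued function of $\alpha\in\mathcal V$ has *type* $(\nu,M)$ if it can be written as
$$\sum_{n\ge0}\frac1{n!}\int f_n(x_1,\dots,x_n)\,\xi_{x_1}(\alpha)\cdots\xi_{x_n}(\alpha)\,d\nu^{\otimes n},\qquad \|f_n\|\le M.$$
The *symbol* of a bounded operator $X$ on $\mathcal H$ is the matrix $\langle\varepsilon(\alpha),X\varepsilon(\alpha)\rangle_{\mathcal F}$. A family of bounded operators is *tame* if its symbols have types $(\nu,M)$ with a common $M$, with all $\nu$ supported in $[0,\infty)\times\mathcal C$ for one compact set $\mathcal C\subset\mathcal V$, and with $\nu([l,l+1]\times\mathcal C)$ bounded uniformly in $l$ and $\nu$.

A product of functions of types $(\nu,M)$ and $(\nu',M')$ has type $(\nu+\nu',MM')$, and their sum has type $(\nu+\nu',M+M')$. By the Dyson series, $U_{b+b_\alpha}(t,0)$ and $I_{b_\alpha}(\infty,0)$ have type $(\nu_0,1)$ with $\nu_0=\sum_j\|G_j\|\,dt\otimes\delta_{v_j}$. The function $e^{i\xi_x(\alpha)}$ has type $(\delta_x,1)$.

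Let $\mathcal O$ be the set of operators $A\otimes e^{i\phi(u)}$, where $A$ is a matrix and $u\in\mathcal V$. From (3.1) and (3.2) we get two examples.

- **(T1)** For $O\in\mathcal O$, the family of all $U_b(t,s)^*O\,U_b(t,s)$, with $t\ge s$ and $b$ arbitrary, is tame.
- **(T2)** A bounded operator that commutes with all $W_+(\alpha)$ is tame.

**Lemma 3.4 (Normal ordering).**

*(a) Let $X$ be tame, with kernels $f_n$, and let $\psi,\psi'\in\mathcal P_r$. With $a_J=\prod_{i\in J}a_{x_i}$,*

$$\langle\psi',X\psi\rangle=\sum_n\frac1{n!}\int\sum_{J\subset\{1,\dots,n\}}\langle a_J\psi',f_n\,a_{J^c}\psi\rangle\,d\nu^{\otimes n}.\tag{3.6}$$

*(b) Let $\ell_m=\langle\psi_m',\cdot\,\psi_m\rangle-\langle\eta_m',\cdot\,\eta_m\rangle$, with all four vectors in $\mathcal P_r$. If $\ell_m(O)\to0$ for each $O\in\mathcal O$, then $\ell_m\to0$ uniformly on every tame family.*

*Proof.* The integrand in (3.6) is bounded by $M(2r)^n\prod|x_i|$. Since $\int|x|\,d\nu<\infty$, the series converges absolutely.

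(a) The identity holds for $\psi=e\otimes\varepsilon(\alpha)$ and $\psi'=e'\otimes\varepsilon(\alpha)$. Comparing Taylor coefficients extends it to the span of the vectors $e\otimes a^*(\alpha_1)\cdots a^*(\alpha_m)\Omega$ with $\alpha_i\in\mathcal V$.

Let $q=\int\chi(s)D_s\,ds$, where $\chi$ is a smooth probability density supported in $[-1,1]$. Two integrations by parts in $s$ gain a factor $\min(1,(tk)^{-2})$. This gives
$$\|q^*h_{(t,u)}\|\le C_\chi(1+t)^{-1-\delta}\|u\|_{\mathcal V},$$
which is $\nu$-integrable. Let $\Pi_m$ project onto at most $m$ bosons, and recall that $a(h)\Gamma(q)=\Gamma(q)a(q^*h)$. After replacing $\psi,\psi'$ by $\Gamma(q)\Pi_m\psi,\Gamma(q)\Pi_m\psi'$, both sides of (3.6) are therefore norm continuous in $\psi,\psi'$. Hence they agree for all $\psi,\psi'$.

The vector $q^*h_x$ is an average of vectors $h_{x'}$ with $|x'|\le C|x|$. Thus $\Gamma(q)\Pi_m\mathcal P_r\subset\mathcal P_{Cr}$, with $C$ independent of $\chi$ and $m$. Let $\chi$ concentrate at $0$, then let $m\to\infty$, and use dominated convergence.

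(b) The functions $s\mapsto e^{s^2\|u\|^2/2}\ell_m(A\otimes e^{is\phi(u)})$ extend to entire functions that are locally bounded uniformly in $m$. By Vitali's theorem their Taylor coefficients tend to zero. By polarization, $\ell_m(A\otimes{:}\phi(h_1)\cdots\phi(h_n){:})\to0$ for all $h_i\in\mathcal V$. These multilinear forms are uniformly bounded on $\mathcal V^n$, so the convergence is uniform on compact sets. In (3.6), the contributions of large $n$ and of large times are uniformly small, and the remaining $h_x$ range over a compact set. ∎

### 3.3 Key estimates

We write $\psi_t=e^{-itH}\psi$.

**Lemma 3.5 (Completeness).** *The operators $\Omega_\pm$ are unitary. In particular $\mathcal H_{pp}=\mathbb C\Psi$.*

*Proof.* **Step 1: $J_\pm$ are onto.** Let $\psi\in\mathcal P_r\cap D(H_f)$ be a unit vector, and define
$$\rho_T=\frac1T\int_0^T|\psi_t\rangle\langle\psi_t|\,dt,\qquad y_{j,T}(k)=\int_0^Te^{is(k+H)}G_j\psi_s\,ds .$$
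The measures $\sigma_{j,T}=(2\pi T)^{-1}\|y_{j,T}(k)\|^2dk$ on $\mathbb R$ have mass at most $\|G_j\|^2$. Along a sequence $T\to\infty$ they converge vaguely to measures $\sigma_j$. By (3.4), for $k>0$,
$$e^{iT(k+H)}a(k)\psi_T=a(k)\psi-i\sum_jv_j(k)\,y_{j,T}(k).$$
Energy conservation bounds $\int k\|a(k)\psi_T\|^2dk$ uniformly in $T$. With (H1), this gives $\sigma_{j,T}(I)=O(1/T)$ for compact $I\subset(0,\infty)$. So $\sigma_j$ is supported in $(-\infty,0]$.

Let $h\in\mathcal V$. The first term of (3.4), applied to $\psi$, tends to zero. After multiplication by $e^{itH}$, the second is a sum of convolutions with the integrable functions $1_{s>0}\langle h,e^{-is\omega}v_j\rangle$. At $k\le0$ their Fourier transforms equal $-i\langle h,(\omega-k)^{-1}v_j\rangle$. Plancherel's theorem gives
$$\limsup_T\operatorname{Tr}\rho_T\,a^*(h)a(h)\le d\sum_j\int|\langle h,(\omega-k)^{-1}v_j\rangle|^2\,d\sigma_j(k)=:\langle h,\gamma h\rangle .$$
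The operator $\gamma$ is trace class, because $\|(\omega-k)^{-1}v_j\|\le\|v_j/\omega\|$ for $k\le0$.

For each finite-dimensional $\mathfrak k\subset\mathcal V$, the restrictions of $\rho_T$ to $\mathbb C^N\otimes\mathcal F(\mathfrak k)$ have bounded mean boson number. They are therefore precompact in trace norm. Choose an orthonormal basis $(h_l)$ of $\mathfrak h$ whose span is a dense subspace of $\mathcal V$. Along a subsequence, the restrictions to the first $M$ modes converge, for every $M$, to a state $\rho^M$. Extend $\rho^M$ by the vacuum in the other modes.

Choose $1\le c_l\to\infty$ with $\sum c_l\langle h_l,\gamma h_l\rangle<\infty$. The operator $\sum c_la^*(h_l)a(h_l)$ has compact resolvent, and its expectations in the $\rho^M$ are bounded. So the $\rho^M$ have a limit point $\rho$, a density matrix on $\mathcal H$ whose restrictions are the $\rho^M$.

Since $\rho_T\in\mathcal P_r$, the functions $u\mapsto\operatorname{Tr}\rho_T(A\otimes e^{i\phi(u)})$ are equicontinuous on $\mathcal V$. Hence $\operatorname{Tr}\rho_TO\to\operatorname{Tr}\rho\,O$ for all $O\in\mathcal O$. The restrictions then converge for every $\mathfrak k$, and Fatou's lemma gives $\rho\in\mathcal P_r$. By Lemma 3.4(b), $\operatorname{Tr}\rho_TX\to\operatorname{Tr}\rho X$ for every tame $X$.

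Taking $X=e^{isH}Oe^{-isH}$ shows that $\rho$ is invariant. Being trace class, it is supported in $\mathcal H_{pp}$. Now take $X=J_+J_+^*$, which is tame by (T2) and commutes with $H$. We get
$$\langle\psi,X\psi\rangle=\operatorname{Tr}\rho_TX\to\operatorname{Tr}\rho X=1 .$$
So $J_+$ is onto, and by time reversal so is $J_-$.

**Step 2: there are no excited eigenvectors.** Let $H\psi=E\psi$ with $E>0$. Both asymptotic annihilation operators vanish on $\psi$. Differentiating the second identity of (3.2) therefore gives
$$\sum_j\int_{\mathbb R}\langle h,e^{it\omega}v_j\rangle\,e^{it(H-E)}G_j\psi\,dt=0,\qquad h\in\mathcal V .$$
By (H1), the functions $\langle h(k),v_j(k)\rangle_{\mathbb C^d}$ can be prescribed freely in $C_c^\infty(0,\infty)$. So each $G_j\psi$ has spectral support in $[E,\infty)$.

Fix $j$ and put $f(\alpha)=\langle W_-(\alpha)\psi,G_jW_-(\alpha)\Psi\rangle$. By (3.2) and the Dyson series,
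$$f(\alpha)=\sum_n\frac1{n!}\sum_{j_1,\dots,j_n}\int_{(-\infty,0]^n}R_{j_1\dots j_n}(t_1,\dots,t_n)\prod_i\xi_{(t_i,v_{j_i})}(\alpha)\,dt ,$$
where the kernels are bounded and symmetric in the pairs $(j_i,t_i)$. Replace $\alpha$ by $z\alpha$ and compare the coefficients of $z^n\bar z^0$:
$$\langle G_j\psi,\Omega_-a^*(\alpha)^n\Omega\rangle=\sum_{j_1,\dots,j_n}\int R_{j_1\dots j_n}\prod_i\langle e^{it_i\omega}v_{j_i},\alpha\rangle\,dt .$$
The left side vanishes if $n=0$. For $n\ge1$ it vanishes if $\operatorname{supp}\alpha\subset(0,E/n)$. By polarization and (H1), the Fourier transform of each kernel vanishes on $(0,E/n)^n$. The kernels are supported in an orthant, so they vanish by (A3). Thus $f\equiv0$.

An operator on $\mathcal F$ is determined by its expectations in the vectors $\varepsilon(\alpha)$. Hence $G_j\operatorname{Ran}\Omega_-$ is orthogonal to $J_-(\psi\otimes\mathcal F)$ for every excited eigenvector $\psi$. By Step 1, $P=\Omega_-\Omega_-^*$ commutes with each $G_j$. It also commutes with $H$ and all $W_-(\alpha)$, hence with all $W(\alpha)$ by (3.2). So $P$ is a matrix that commutes with the $G_j$ and with $K$, and (H2) gives $P=1$. Therefore $\mathcal H_{pp}=\mathbb C\Psi$, and Step 1 completes the proof. ∎

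**Lemma 3.6 (Loss of memory).** *As $t\to\infty$,*
$$\langle\psi_t',X\psi_t\rangle-\langle\psi',\psi\rangle\langle\Psi,X\Psi\rangle\to0,$$
*uniformly for $\psi,\psi'\in\mathcal P_r$ and for $X$ in a tame family.*

*Proof.* By Lemmas 3.2 and 3.4(b), it suffices to treat a single $O=A\otimes e^{i\phi(u)}$. Put $O_t=e^{itH}Oe^{-itH}-\langle\Psi,O\Psi\rangle$. By (1.3) and (3.2), $\|[O_t,W_+(\alpha)]\|\to0$. The $W_+(\alpha)$ act irreducibly by Lemma 3.5, so the weak limit points of $O_t$ are scalars. Since $\langle\Psi,O_t\Psi\rangle=0$, we conclude that $O_t\to0$ weakly.

With $I=I_{b_\alpha}(t,0)$, (3.1) gives
$$W(\alpha)^*O_tW(\alpha)=I^*O_tI+\big(e^{i\xi_{(t,u)}(\alpha)}-1\big)\,I^*e^{itH}Oe^{-itH}I .$$
Insert the resulting kernels into (3.6). Those of the first term are vacuum expectations of multiple commutators of $O_t$ with fixed bounded operators, so they tend to zero pointwise. Their contribution vanishes uniformly in $\psi,\psi'$ by dominated convergence. Each integrand of the second term has at least one variable equal to $(t,u)$, so that term contributes $O(|(t,u)|)$. ∎

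**Lemma 3.7 (Stability).** *Let $H_\kappa$ be a smooth family, with phases fixed by $\langle\Psi,\Psi_\kappa\rangle\ge0$. The following statements hold for small $\kappa$, with constants uniform in $\psi\in\mathcal P_r$.*

*(a) $\|(e^{-itH_\kappa}-e^{-itH})\psi\|\le C|\kappa|$ for all $t\ge0$.*

*(b) $\Psi_\kappa$ and $\Omega_{+,\kappa}^*\psi$ are differentiable at $0$, with difference quotients bounded by $C$.*

*(c) Let $b=b_\kappa$ be differentiable at $0$ in $L^1$. Then $I_b(0,-\infty)\Psi$ and $\Omega_+^*I_b(\infty,0)\psi$, formed with $H_\kappa$, are differentiable at $0$. Their derivatives are bounded by $C\big(1+\int(\|b\|+\|\dot b\|)\big)$, where the integral is over the half-line concerned.*

*Proof.* **Step 1: continuity of the ground state.** By (3.5),

$$\|a(k)\Psi\|\le C\sum_j\frac{|v_j(k)|}k,\qquad \|\partial_ka(k)\Psi\|\le C\sum_j\Big(\frac{|v_j'(k)|}k+\frac{|v_j(k)|}{k^2}\Big).\tag{3.7}$$

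Let $\mathsf T$ be the operator on $\mathfrak h$ with quadratic form $\int(k^{-2\delta}+k^2)(|h|^2+k^2|h'|^2)\,dk$. It satisfies $\mathsf T\ge1$ and has compact resolvent, so $d\Gamma(\mathsf T)$ has compact resolvent. The bounds (3.7) control the expectation of $d\Gamma(\mathsf T)$ by the $\mathcal V$-norms of the $v_j$. Hence $\{\Psi_\kappa\}$ is precompact, and (H3) gives $\Psi_\kappa\to\Psi$.

The identity $\langle\Psi,(H_\kappa-H)\Psi_\kappa\rangle=0$ now shows that the subtracted ground-state energy is differentiable at $0$. We may therefore define
$$\Theta:=\dot H=\dot K+\sum_j\big(\dot G_j\phi(v_j)+G_j\phi(\dot v_j)\big).$$
By Duhamel's formula and Lemma 3.2, $e^{-itH_\kappa}\psi$ is differentiable at $0$, with difference quotients bounded by $Ct$.

**Step 2: a contraction.** Put $Y_\kappa(t)=e^{-itH_\kappa}-e^{-itH}$ and
$$m_\kappa=|\kappa|+\sup_{t\ge0,\ \psi\in\mathcal P_r}\|Y_\kappa(t)\psi\|,\qquad \eta_\kappa=|\kappa|+\|\Psi_\kappa-\Psi\| .$$
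By (3.1), $Y_\kappa(t)(e\otimes\varepsilon(\alpha))$ is $W(e^{-it\omega}\alpha)$ applied to a difference of two Dyson series. Their $n$-th terms are products of $n+1$ unitary groups and $n$ drives, applied to $e\otimes\Omega$. Replace these factors one at a time. By Lemma 3.2(a), each difference acts on a bounded multiple of a vector in $\mathcal P_r$. The difference of the series therefore has type $(\nu_\kappa,Cm_\kappa)$, where
$$\nu_\kappa=C\,dt\otimes\sum_j\big(\delta_{v_j}+\delta_{v_{j,\kappa}}+\delta_{(v_{j,\kappa}-v_j)/\kappa}\big).$$
The number $2n+1$ of replacements is absorbed into the constant in $\nu_\kappa$. The form factors appearing here lie in a compact subset of $\mathcal V$. So the family $m_\kappa^{-2}Y_\kappa(t)^*Y_\kappa(t)$ is tame.

Lemma 3.6 provides a time $s$, independent of $\kappa$, $t$ and $\psi$, such that
$$\|Y_\kappa(t)\psi_s\|^2\le\|Y_\kappa(t)\Psi\|^2+\tfrac14m_\kappa^2 .$$
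We also have $\|Y_\kappa(t)\Psi\|\le2\eta_\kappa$ and $Y_\kappa(t+s)\psi=e^{-itH_\kappa}Y_\kappa(s)\psi+Y_\kappa(t)\psi_s$. Together these give $m_\kappa\le C(1+s)|\kappa|+2\eta_\kappa+m_\kappa/2$. Since $m_\kappa<\infty$, it follows that $m_\kappa\le C\eta_\kappa$.

**Step 3: differentiability of the ground state.** By Step 2 and its time-reversed version, $\|Y_\kappa(t)G_j\Psi\|\le C\eta_\kappa$ for all real $t$. The functions $(1+|E|)^{-l}$, $l=1,2$, have integrable Fourier transforms. Hence
$$\big\|\big((H_\kappa+k)^{-l}-(H+k)^{-l}\big)G_j\Psi\big\|\le Ck^{-l}\eta_\kappa .$$
By (3.5), the vectors $p_\kappa=(\Psi_\kappa-\Psi)/\eta_\kappa$ obey (3.7) with form factors from a bounded subset of $\mathcal V$. So they are precompact. Moreover,
$$Hp_\kappa=-\eta_\kappa^{-1}(H_\kappa-H)\Psi_\kappa,\qquad \langle\Psi,p_\kappa\rangle\to0 .$$
If $\kappa/\eta_\kappa\to0$ along a sequence, a limit point of $p_\kappa$ would be a unit vector in $\ker H$ orthogonal to $\Psi$. This contradicts (H3). Thus $\eta_\kappa\le C|\kappa|$, which proves (a). Every limit point $p$ of $(\Psi_\kappa-\Psi)/\kappa$ satisfies $Hp=-\Theta\Psi$ and $p\perp\Psi$. These conditions determine $p$, so $\dot\Psi$ exists.

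**Step 4: the wave operator.** Testing on asymptotic coherent vectors shows that $e^{itH}e^{-itH_\kappa}$ tends weakly to $\langle\Psi,\Psi_\kappa\rangle\,\Omega_+\Omega_{+,\kappa}^*$. By (a), the operators $V_\kappa=(\Omega_{+,\kappa}^*-\Omega_+^*)/\kappa$ are uniformly bounded on $\mathcal P_r$. In particular $\Omega_{+,\kappa}^*\to\Omega_+^*$ strongly.

By (3.2), $\Omega_+^*W(\alpha)=W(\alpha)\Omega_+^*I_{b_\alpha}(\infty,0)$. Using $\Omega_+^*e^{itH}=e^{itH_f}\Omega_+^*$, the replacement argument of Step 2 shows that the family $(V_\kappa-V_{\kappa'})^*(V_\kappa-V_{\kappa'})$ is tame. Lemma 3.6 gives
$$\|(V_\kappa-V_{\kappa'})\psi_s\|^2\le\|(V_\kappa-V_{\kappa'})\Psi\|^2+o(1)\qquad(s\to\infty),$$
uniformly in $\kappa,\kappa'$. The vector $V_\kappa\Psi=-\Omega_{+,\kappa}^*(\Psi_\kappa-\Psi)/\kappa$ converges by Step 3. Finally,
$$e^{-isH_f}V_\kappa\psi=V_\kappa\psi_s+\kappa^{-1}\Omega_{+,\kappa}^*Y_\kappa(s)\psi ,$$
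and the last term converges for fixed $s$. So $V_\kappa\psi$ is Cauchy as $\kappa\to0$, which proves (b).

**Step 5: proof of (c).** Differentiate the Dyson series by the product rule, letting each difference act on a multiple of a vector in $\mathcal P_r$. Parts (a) and (b) justify this by dominated convergence. On an interval with $\int\|b\|\le1$, they bound the derivative by $C(1+\int\|\dot b\|)$, whatever the length of the interval. Divide the half-line into at most $1+\int\|b\|$ such intervals and use Lemma 3.2(a). ∎

We turn to stationary thermal radiation. Let $z(k)=(2\pi)^{-1/2}\int_{\mathbb R}e^{iks}d\mathsf B(s)$ be complex white noise. The field $\alpha=\sqrt{n_\beta}\,z$ does not lie in $\mathfrak h$, but it defines the Gaussian processes

$$\xi_{(t,u)}=2\operatorname{Re}\int_{\mathbb R}\varrho_u(t-s)\cdot d\mathsf B(s),\qquad \varrho_u(t)=\frac1{\sqrt{2\pi}}\int_0^\infty\bar u\,\sqrt{n_\beta}\,e^{-ikt}dk,\quad \varrho_u\in L^2 .\tag{3.8}$$

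The corresponding *stationary drive* $(b,\dot b)$ is a moving average, and hence ergodic. For any drive and any $c\in\mathbb R$, put
$$\Theta_b(t,s)=U_b(t,s)^*\big(\Theta+\dot b(t)\big)U_b(t,s),\qquad \Delta_{[s,s']}=\sup_{\psi\in\mathcal P_r}\Big\|\int_s^{s'}\big(\Theta_b(t,s)-c\big)\psi\,dt\Big\| .$$

**Lemma 3.8 (Ergodicity).** *For the stationary drive there is a constant $c$, independent of $r$, such that $\ell^{-1}\Delta_{[0,\ell]}\to0$ in $L^2(\mathbb P)$ as $\ell\to\infty$.*

*Proof.* Let $O\in\mathcal O$ and $X_s=U_b(0,s)^*O\,U_b(0,s)$ for $s\le0$. This family is tame by (T1). Given $\epsilon>0$, choose $\ell$ so that the error in Lemma 3.6 at time $\ell$ is at most $\epsilon$.

A centered Gaussian measure gives positive mass to every ball around $0$, so $\mathbb P(\int_0^\ell\|b\|<\epsilon)>0$. By ergodicity there is almost surely an $s\le0$ with $\int_{s-\ell}^s\|b\|<\epsilon$. Then $\|U_b(s,s-\ell)-e^{-i\ell H}\|<\epsilon$. For all $s'\le s-\ell$ and $\psi,\psi'\in\mathcal P_r$, it follows that
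$$|\langle\psi',X_{s'}\psi\rangle-\langle\psi',\psi\rangle\langle\Psi,X_s\Psi\rangle|\le\epsilon(1+2\|O\|).$$
Thus $X_{s'}$ converges to a random scalar as $s'\to-\infty$, uniformly as a form on $\mathcal P_r$. By Lemma 3.2(b), $\epsilon^{-1}\sin(\epsilon\phi(u))\to\phi(u)$ uniformly on $\mathcal P_r$. The same convergence therefore holds with $\Theta$ in place of $O$.

We obtain a stationary real process $\vartheta_t$, independent of $r$ and satisfying $|\vartheta_t|\le C+\|\dot b(t)\|$, for which
$$\epsilon(t,s):=\sup_{\psi,\psi'\in\mathcal P_{2r}}|\langle\psi',(\Theta_b(t,s)-\vartheta_t)\psi\rangle|$$
tends to zero in $L^2(\mathbb P)$ as $t-s\to\infty$. For $0\le s\le t$ and $\psi\in\mathcal P_r$, Lemma 3.2 gives
$$|\langle(\Theta_b(s,0)-\vartheta_s)\psi,(\Theta_b(t,0)-\vartheta_t)\psi\rangle|\le C(1+\|\dot b(s)\|)\,\epsilon(t,s).$$
Integrating over $s$ and $t$ yields $\mathbb E\sup_\psi\|\int_0^\ell(\Theta_b(t,0)-\vartheta_t)\psi\,dt\|^2=o(\ell^2)$. The mean ergodic theorem for $\vartheta_t$ finishes the proof, with $c=\mathbb E\vartheta_0$. ∎

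The next lemma represents the Gibbs state in terms of the same drive. It is proved in Appendix B.

**Lemma 3.9.** *Let $b$ be the stationary drive, and let $e$ run through an orthonormal basis of $\mathbb C^N$. There are random vectors $\chi_e$, a random variable $M$ with all moments finite, and $r=r(\beta)$, such that $\chi_e\in M\mathcal P_r$ and, for every $t\ge0$,*

$$Z=\mathbb E\sum_e\|\chi_e\|^2,\qquad -\beta^{-1}\dot Z=\mathbb E\sum_e\langle\chi_e,\Theta_b(t,0)\chi_e\rangle .\tag{3.9}$$

*Moreover, $Z(\beta)\to N$ as $\beta\to0$, and $Z(\beta)\to1$ as $\beta\to\infty$.*

### 3.4 Proof of Theorem 2.1

Unitarity follows from Lemma 3.5, and differentiability from (3.3) and Lemma 3.7. Differentiating $S_\kappa^*S_\kappa=1$ between coherent vectors shows that $Q$ is symmetric.

**The constant $c$.** Average the second identity in (3.9) over $t\in[0,\ell]$. This gives
$$|\beta^{-1}\dot Z+cZ|\le N\ell^{-1}\,\mathbb E\big(M^2\Delta_{[0,\ell]}\big).$$
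The right side tends to zero by Lemma 3.8. So $c=\dot F(\beta)$.

**Reduction to the interior of the pulse.** With $b=b_\alpha$, formula (3.3) can be written as
$$S\varepsilon(\alpha)=W(\alpha)e^{iLH_f}\,\big[\Omega_+^*I_{b(\cdot+L)}(\infty,0)\big]\,U_b(L,0)\,\big[I_b(0,-\infty)\Psi\big].$$
The last bracket is the limit of $U_b(0,s)\Psi$ as $s\to-\infty$, so it lies in $\mathcal P_r$. On $\mathcal P_r$, Duhamel's formula gives $i\dot U_b(L,0)=U_b(L,0)\int_0^L\Theta_b(t,0)\,dt$. Applying Lemma 3.7(c) to the two brackets, we find

$$\|(Q-cL)\varepsilon(\alpha)\|\le\Delta_{[0,L]}+C\Big(1+\int_{\mathbb R\setminus[0,L]}(\|b\|+\|\dot b\|)\,dt\Big).\tag{3.10}$$

The squared Hilbert–Schmidt norm of $(Q-cL)\rho_{\beta,L}^{1/2}$ equals $\mathbb E\|(Q-cL)\varepsilon(\alpha_L)\|^2$. It remains to show that, for $\alpha=\alpha_L$, the right side of (3.10) is $o(L)$ in $L^2(\mathbb P)$.

The pulse gives
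$$\xi^L_{(t,u)}=2\operatorname{Re}\int_0^L\varrho_u^L(t-s)\cdot d\mathsf B(s),$$
where $\varrho_u^L$ is defined as in (3.8) with the additional factor $\zeta(Lk)$. The variances of these variables are uniformly bounded, and $\varrho_u^L\to\varrho_u$ in $L^2$.

**The tails.** Since $u'$ and $u/k$ lie in $L^2$, the $k$-derivative of $\bar u\,\zeta(Lk)\sqrt{n_\beta}$ has $L^2$-norm $O(L^{1/2})$. Therefore $\|t\varrho_u^L\|_2\le CL^{1/2}$, and
$$\int\operatorname{dist}(t,[0,L])^2\,\mathbb E|\xi^L_{(t,u)}|^2\,dt\le CL^2 .$$
Split the integral in (3.10) at distance $R$ from $[0,L]$, and use the Cauchy–Schwarz inequality on the outer part. Its $L^2(\mathbb P)$-norm is at most $C(R+LR^{-1/2})$. For $R=L^{2/3}$ this is $O(L^{2/3})$.

**The interior.** By Lemma 3.2(a), $\Delta$ is subadditive over adjacent intervals. For an interval $I$ of fixed length, $\Delta_I\le C+\int_I\|\dot b\|$. Duhamel's formula and Lemma 3.2 also give
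$$|\Delta_I(b,\dot b)-\Delta_I(b',\dot b')|\le C\big(1+\|\dot b\|_{L^1(I)}\big)\|b-b'\|_{L^1(I)}+\|\dot b-\dot b'\|_{L^1(I)} .$$
We have $\mathbb E|\xi^L_{(t,u)}-\xi_{(t,u)}|^2\to0$ uniformly for $t\in[\sqrt L,L-\sqrt L]$. Divide $[0,L]$ into blocks of length $\ell$. On all but $O(\sqrt L)$ of them, the pulse may be replaced by the stationary drive with an error that tends to zero uniformly. Hence
$$\limsup_{L\to\infty}L^{-1}\|\Delta_{[0,L]}^{\rm pulse}\|_{L^2(\mathbb P)}\le\ell^{-1}\|\Delta_{[0,\ell]}^{\rm stat}\|_{L^2(\mathbb P)} .$$
Letting $\ell\to\infty$ and using Lemma 3.8 completes the proof. ∎

### 3.5 Proof of Theorem 2.2

For the family (2.2), scaling the Dyson series of Appendix B gives $Z_\kappa(\beta)=Z(e^\kappa\beta)$. That series also shows that $Z_\kappa$ is $C^1$ in $\kappa$. Thus $Z$ is $C^1$ in $\beta$, and $\dot F=\mathcal E$. Theorem 2.1 and (1.5) give the first identity in (2.3), which can be written as
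$$\frac{d}{dT}\log Z(1/T)=\frac{\pi d}{12}\,\bar\tau(T).$$
Integrating this and using the two limits in Lemma 3.9 gives the second identity in (2.3), and (2.4). ∎

### 3.6 Proof of Theorem 2.3

We use a cluster expansion; see [1, 14] for related expansions in this model.

Let $\mathsf c(s)=\int_0^\infty v_1^2e^{-sk}dk$. Rotating the $k$-contour shows that $|\mathsf c(s)|\le C(1+|s|)^{-2-2\mu}$ on closed subsectors of $|\arg s|<3\pi/4$. The thermal covariance is $\sum_{m\in\mathbb Z}\mathsf c(|s+m\beta|)$. After scaling the time variables by $\beta$, the Dyson series of $Z$ in $g$ therefore converges and is holomorphic in this sector.

Write $\beta=te^{i\varphi}$ with $t\ge1$ and $|\varphi-(\pi+\theta)/2|\le\theta/4$. Put
$$\mathsf d=-e_1e^{i\varphi},\qquad w(x)=g^2e^{2i\varphi}\,\mathsf c(e^{i\varphi}|x|).$$
Then $\operatorname{Re}\mathsf d$ is bounded below by a positive constant. The series gives
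$$e^{\beta(e_1-\lambda_0)}Z(\beta)=e^{-\mathsf dt}+\Xi_t .$$
Here $\Xi_t$ is an integral over families of disjoint proper arcs of $\mathbb R/t\mathbb Z$, on which the atom is in its lower level, together with pairings of their endpoints. An arc of length $y$ has weight $e^{-\mathsf dy}$, and a pair at separation $x$ has weight $\sum_mw(x+mt)$.

**The expansion.** Arcs and pairs form cycles, which we take as polymers. A polymer is a closed walk on the circle with real steps $y_1,x_1,\dots,y_m,x_m$, whose $y$-steps trace disjoint arcs. Its weight is
$$(2m)^{-1}\prod_ie^{-\mathsf d|y_i|}w(x_i).$$
One integrates over the starting point and over all steps but the last. The last step is summed over the values that close the walk. Two polymers are incompatible if they have overlapping arcs.

Let $\ell=\sum(|y_i|+|x_i|)$ be the length of a polymer, and let $\mathsf a=\frac12\operatorname{Re}\mathsf d\,\sum(1+|y_i|)$. The function $(1+|x|)^{1+\mu}|w(x)|$ has integral $O(g^2)$, and its periodization is $O(g^2)$. The starting points for which one polymer meets another have measure at most $\sum(1+|y_i|)\sum(1+|y_j'|)$. So criterion (A4) holds for small $g$, even after the weights are multiplied by $(1+\ell)^{1+\mu}$.

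Consequently, the clusters of total length at least $R$ contribute at most $CtR^{-1-\mu}$ to $\log\Xi_t$. Those of total length less than $t/2$ lift to clusters on $\mathbb R$. Let $p$ be the sum over clusters on $\mathbb R$ whose first polymer starts at $0$. Then $p=O(g^2)$ and $\log\Xi_t=tp+O(t^{-\mu})$. For small $g$ this gives

$$e^{\beta(e_1-\lambda_0)}Z(\beta)=e^{tp}\big(1+O(t^{-\mu})\big).\tag{3.11}$$

**Identification of $p$.** Let $H_n^\theta$ and $\lambda_1^{(n)}$ be as in (A2), and let $\Phi$ be the upper level tensored with the vacuum. Consider
$$\big\langle\Phi,\exp\big(-te^{i\varphi}(H_n^\theta-e_1)\big)\Phi\big\rangle .$$
This is the partition function of the same polymer gas on $[0,t]$, with $w$ replaced by a function $w_n$. Since $0<\varphi-\theta\le\pi/2-\theta/4$, the $w_n$ obey the bound for $w$ uniformly in $n$, and they converge to $w$ pointwise. The matrix element therefore equals $e^{tp_n+o(t)}$. Here $p_n\to p$, and $p_n$ is holomorphic in $g$ on a disc independent of $n$.

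Fix $n$. At $g=0$, the operator $e^{i\varphi}(H_n^\theta-e_1)$ is normal and sectorial. It has the simple eigenvalue $0$, and the rest of its spectrum has real part bounded below by a positive constant. Ordinary perturbation theory then gives $p_n=e^{i\varphi}(e_1-\lambda_1^{(n)})$ for $g$ sufficiently small, depending on $n$. By analyticity and (A2), this identity holds on a disc independent of $n$. Letting $n\to\infty$ gives $p=e^{i\varphi}(e_1-\lambda_1)$.

Now (3.11) is the first assertion, uniformly in $\varphi$. Cauchy's estimate for $\log(e^{\beta(\lambda_1-\lambda_0)}Z)$, together with (2.3), gives the second. ∎

## Appendix A: Previous results used in this work

**(A1)** [21] The two-level Spin-Boson Hamiltonian with real form factor $v$ satisfying $v,\,v/\omega\in L^2$ has a unique ground state at every coupling.

**(A2)** [5, Proposition 2.1, Theorem 2.5 and its proof] Fix $\theta\in(0,\pi/16)$. Let $H_n^\theta$ be the dilated Hamiltonian of Section 1.2, restricted to bosons above a suitable sequence of infrared cut-offs tending to $0$. There is $g_0>0$ such that its isolated eigenvalues $\lambda_1^{(n)}$ issuing from $e_1$ are holomorphic in $|g|<g_0$ and converge there to $\lambda_1$.

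**(A3)** [25, Section 2-5] If the Fourier transform of a tempered distribution supported in an orthant vanishes on a nonempty open set, then the distribution is zero.

**(A4)** [26, Theorem 1] Consider a hard-core polymer gas with complex activity measure $\mathsf m$. Suppose that there is a function $\mathsf a\ge0$ with $\int e^{\mathsf a}d|\mathsf m|<\infty$ such that, for every polymer $A$,
$$\int_{A'\text{ incompatible with }A}e^{\mathsf a(A')}\,d|\mathsf m|(A')\le\mathsf a(A).$$
Then the partition function is the exponential of the cluster series. That series converges absolutely and is bounded by $\int e^{\mathsf a}d|\mathsf m|$.

## Appendix B: Proof of Lemma 3.9

Put $y=(1-e^{-\beta\omega})^{-1/2}z$, so that $\alpha=\sqrt{n_\beta}\,z=e^{-\beta\omega/2}y$. For $0\le s\le\beta/2$, let
$$f_\beta(s)=\sum_jG_j\big(\langle v_j,e^{-s\omega}y\rangle+\langle e^{-(\beta-s)\omega}y,v_j\rangle\big).$$
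Define $\chi_e$ as the value at $s=\beta/2$ of the solution of $\chi'=-(H+f_\beta(s))\chi$ with $\chi(0)=e\otimes\Omega$. Set $M=\exp\int_0^{\beta/2}\|f_\beta\|$.

**Bounds.** Since $H\ge0$, we have $\|\chi_e\|\le M$. Using $(1-e^{-x})^{-1}\le1+1/x$,

$$\mathbb E\|f_\beta(s)\|^2\le C\sum_j\int|v_j|^2e^{-2sk}\Big(1+\frac1{\beta k}\Big)dk\le C(1+\beta^{-1})(1+s)^{-2-2\delta}.\tag{B.1}$$

As $f_\beta$ is Gaussian, Jensen's inequality shows that each moment of $M$ is bounded uniformly in $\beta>0$.

Commute $a_{x_1},\dots,a_{x_n}$ through the evolution until they reach the vacuum, using the imaginary-time version of (3.4). This gives
$$\|a_{x_1}\cdots a_{x_n}\chi_e\|\le M\prod_i\sum_j\|G_j\|\int_0^{\beta/2}|\langle h_{x_i},e^{-s\omega}v_j\rangle|\,ds .$$
The vectors $e^{-s\omega}v_j$, $s\le\beta/2$, are bounded in $\mathcal V$. So (1.3) yields $\chi_e\in M\mathcal P_r$ for large $r$.

**The identities (3.9).** First take finitely many modes, and let $y$ be an arbitrary vector. Commute $e^{a^*(y)}$ to the left through $e^{-\beta H/2}$. Then write $e^{a^*(\alpha)}=e^{\|\alpha\|^2/2}W(\alpha)e^{a(\alpha)}$, and commute $e^{a(\alpha)}$ to the right. The result is
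$$e^{-\beta H/2}\big(e\otimes\varepsilon(y)\big)=e^{(\|\alpha\|^2-\|y\|^2)/2}\,W(\alpha)\chi_e .$$
We compute traces in the coherent states $\varepsilon(y)$. Here $\|y\|^2-\|\alpha\|^2=\|z\|^2$, and the Jacobian of $z\mapsto y$ is $\operatorname{Tr}e^{-\beta H_f}$. Hence
$$\frac{\operatorname{Tr}(e^{-\beta H}X)}{\operatorname{Tr}e^{-\beta H_f}}=\mathbb E\sum_e\langle W(\alpha)\chi_e,X\,W(\alpha)\chi_e\rangle .$$
The choice $X=1$ gives the first identity in (3.9). For $X=e^{itH}\Theta e^{-itH}$, the left side is independent of $t$ and equals $-\beta^{-1}\dot Z$. Then (3.1) gives the second identity.

To pass to the continuum, expand both sides in Dyson series around $H_f$ and apply Wick's theorem. For fixed $\beta$ and $t$, the $n$-th terms are $O(C^n/\sqrt{n!})$, uniformly in $\epsilon$ and for data in bounded sets. The same holds for their derivatives with respect to the data. Each term is an integral over a bounded set of times of a polynomial in the covariances. These covariances are Riemann sums of the form
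$$\epsilon\sum_k\overline{u(k)}\,u'(k)\,p(k),\qquad u,u'\in\mathcal V,$$
with $p$ continuous and $|p(k)|\le C(1+1/k)$. They converge boundedly to the corresponding integrals. So $Z$ exists, it is a smooth function of the data, and (3.9) holds.

**High temperature.** As $\beta\to0$, (B.1) shows that $\int_0^{\beta/2}\|f_\beta\|\to0$ in $L^2(\mathbb P)$. Hence $\chi_e\to e\otimes\Omega$ in $L^2(\mathbb P)$, and $Z\to N$.

**Low temperature.** As $\beta\to\infty$, (B.1) and dominated convergence give
$$1_{[0,\beta/2]}f_\beta\to f(s):=\sum_jG_j\langle v_j,e^{-s\omega}z\rangle\qquad\text{in }L^1(ds;L^2(\mathbb P)).$$
Also $e^{-sH}\to|\Psi\rangle\langle\Psi|$ strongly. Expand $\chi_e$ in powers of $f_\beta$ and use the uniform moment bounds on $M$. We find that $\chi_e\to\big(\sum_nc_n(z)\big)\Psi$ in $L^2(\mathbb P)$, where
$$c_n(z)=(-1)^n\int_{0<s_1<\dots<s_n}\big\langle\Psi,f(s_n)e^{-(s_n-s_{n-1})H}\cdots f(s_1)e^{-s_1H}(e\otimes\Omega)\big\rangle\,ds .$$
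This is a holomorphic polynomial of degree $n$ in $z$. Its kernel is square integrable, because $\int_0^\infty\|e^{-s\omega}v_j\|\,ds<\infty$.

To identify the kernel, take a deterministic $z\in C_c^\infty(\mathbb R_+;\mathbb C^d)$. Let $\chi(s)$ solve the evolution equation above with $f$ in place of $f_\beta$. Inserting $e^{-sH}$ next to $\Psi$ and commuting as before gives
$$\langle\Psi,e\otimes e^{a^*(z)}\Omega\rangle=\langle e^{a(e^{-s\omega}z)}\Psi,\chi(s)\rangle .$$
As $s\to\infty$, we have $e^{-s\omega}z\to0$ in $\mathcal V$. Since $\Psi\in\mathcal P_r$, the right side tends to $\sum_nc_n(z)$. Thus
$$c_n(z)=\frac1{n!}\langle\Psi,e\otimes a^*(z)^n\Omega\rangle .$$
For white noise $z$, these polynomials are orthogonal in $L^2(\mathbb P)$, and $\mathbb E|c_n|^2$ is the squared norm of the component of $\Psi$ with $n$ bosons and atomic state $e$. Summing over $n$ and $e$ gives $Z(\beta)\to\|\Psi\|^2=1$. ∎

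## References

[1] A. Abdesselam, *The ground state energy of the massless spin-boson model*, arXiv:1005.4366.

[2] I. Affleck, A. W. W. Ludwig, *Universal noninteger "ground-state degeneracy" in critical quantum systems*, Phys. Rev. Lett. 67 (1991).

[3] J. Albert, A. Homrich, *Imprints of asymptotic freedom on confining strings*, arXiv:2602.15097.

[4] V. Bach, J. Fröhlich, A. Pizzo, *An infrared-finite algorithm for Rayleigh scattering amplitudes, and Bohr's frequency condition*, Commun. Math. Phys. 274 (2007).

[5] M. Ballesteros, D.-A. Deckert, F. Hänle, *Analyticity of resonances and eigenvalues and spectral properties of the massless Spin-Boson model*, arXiv:1801.04021.

[6] M. Ballesteros, D.-A. Deckert, F. Hänle, *Relation between the resonance and the scattering matrix in the massless Spin-Boson model*, arXiv:1801.04843.

[7] M. Ballesteros, D.-A. Deckert, F. Hänle, *One-boson scattering processes in the massless Spin-Boson model – A non-perturbative formula*, arXiv:1907.03013.

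[8] P. Baratella, J. Elias Miró, E. Gendy, *Thermodynamics from the S-matrix reloaded, with applications to QCD and the confining flux tube*, arXiv:2408.06729.

[9] M. Sh. Birman, M. G. Krein, *On the theory of wave operators and scattering operators*, Dokl. Akad. Nauk SSSR 144 (1962).

[10] J. M. Chaiken, *Finite-particle representations and states of the canonical commutation relations*, Ann. Phys. 42 (1967).

[11] R. Dashen, S.-K. Ma, H. J. Bernstein, *S-matrix formulation of statistical mechanics*, Phys. Rev. 187 (1969).

[12] R. Dashen, R. Rajaraman, *Narrow resonances in statistical mechanics*, Phys. Rev. D 10 (1974).

[13] W. De Roeck, M. Griesemer, A. Kupiainen, *Asymptotic completeness for the massless spin-boson model*, arXiv:1301.2357.

[14] W. De Roeck, A. Kupiainen, *Approach to ground state and time-independent photon bound for massless spin-boson models*, arXiv:1109.5582.

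[15] W. E, K. Khanin, A. Mazel, Ya. Sinai, *Invariant measures for Burgers equation with stochastic forcing*, Ann. of Math. 151 (2000).

[16] J. Faupin, I. M. Sigal, *On Rayleigh scattering in non-relativistic quantum electrodynamics*, arXiv:1211.0268.

[17] C. Gérard, *On the existence of ground states for massless Pauli–Fierz Hamiltonians*, Ann. Henri Poincaré 1 (2000).

[18] V. Glaser, H. Lehmann, W. Zimmermann, *Field operators and retarded functions*, Nuovo Cimento 6 (1957).

[19] M. Griesemer, V. Kußmaul, *On Rayleigh scattering in the massless Nelson model*, preprint.

[20] D. Hasler, *On one photon scattering in non-relativistic qed*, arXiv:2106.07789.

[21] M. Hirokawa, F. Hiroshima, J. Lőrinczi, *Spin-boson model through a Poisson-driven stochastic process*, Math. Z. 277 (2014).

[22] B. R. Mollow, *Pure-state analysis of resonant light scattering: Radiative damping, saturation, and multiphoton effects*, Phys. Rev. A 12 (1975).

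[23] D. Schubring, *Free energy from forward scattering in 1+1d*, arXiv:2408.00729.

[24] B. Simon, *Resonances in n-body quantum systems with dilatation analytic potentials and the foundations of time-dependent perturbation theory*, Ann. of Math. 97 (1973).

[25] R. F. Streater, A. S. Wightman, *PCT, Spin and Statistics, and All That*, Benjamin, 1964.

[26] D. Ueltschi, *Cluster expansions and correlation functions*, Moscow Math. J. 4 (2004), 511–522.

[27] Y. Wang, M. J. Gullans, X. Na, S. Whitsitt, A. V. Gorshkov, *Universal scattering with general dispersion relations*, arXiv:2103.09830.
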